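\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Schauder Bases of Translates]{Schauder Bases of Translates and Sampling below the Critical Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Schauder basis for $L^2(\R)$ that consists of translates of a single function. This disproves a conjecture of Olson and Zalik from 1992, and also the conjectured density theorem for Gabor Schauder bases. The construction works in $L^p(\R^d)$ for every finite $p>(1+\sqrt5)/2$, and the set of translations has Beurling density zero. We also show that, after an arbitrarily small change of a spectrum of finite measure, its Paley-Wiener space has a Schauder basis of reproducing kernels of density zero. The proofs use limit operators, the Bohr compactification, conditional bases, and random signs.
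\end{abstract}

\maketitle

\section{Introduction}

The integer translates of the cardinal sine are an orthonormal basis for the functions in $L^2(\R)$ with spectrum in $[-1/2,1/2]$. Can the translates $T_\lambda g=g(\cdot-\lambda)$ of one function be a basis for all of $L^2(\R)$? The following obstructions are due to Olson and Zalik~\cite{OZ}, Christensen, Deng and Heil~\cite{CDH}, and Deng and Heil~\cite{DH}.

\begin{thm*}[A]
Let $g\in L^2(\R)$ and let $(\lambda_n)$ be a real sequence.

(i) The system $(T_{\lambda_n}g)$ is neither a Riesz basis nor a frame for $L^2(\R)$.

(ii) If it is a Schauder basis for $L^2(\R)$, then $(\lambda_n)$ is uniformly separated and $g\notin L^1(\R)$.
\end{thm*}

Here $(x_n)$ is a Schauder basis if every vector has a unique norm convergent expansion $\sum_{n\ge1}c_nx_n$. Theorem~A is a statement about density. By Landau's theorem~\cite{Lan}, stable recovery of the functions with spectrum $\Sigma$ takes at least $|\Sigma|$ samples per unit length. The spectrum $\Sigma=\R$ would call for infinite density, and a separated set cannot supply it. Olson and Zalik conjectured that $L^2(\R)$ has no Schauder basis of translates at all. We show that the conjecture is false.

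\begin{thm*}[B]
There exist $g\in L^2(\R)$ and a real sequence $(\lambda_n)$ such that $(T_{\lambda_n}g)$ is a Schauder basis for $L^2(\R)$.
\end{thm*}

The same question has been asked for $L^p$, see~\cite{OSSZ,LT}. Call a sequence of distinct numbers \emph{sparse} if $\inf_{m\ne n}|\lambda_n-\lambda_m|\to\infty$ as $n\to\infty$. A sparse sequence has upper Beurling density $D^+=0$. Our main result contains Theorem~B.

\begin{thm*}[C]
Let $(1+\sqrt5)/2<p<\infty$. There exist a real-valued $g\in L^p(\R)\cap C^\infty(\R)$ and a sparse sequence $(\lambda_n)$ such that $(T_{\lambda_n}g)$ is a Schauder basis for $L^p(\R)$. Such functions $g$ are dense among the real-valued functions in $L^p(\R)$. Moreover, $L^p(\R^d)$ has a Schauder basis of translates of one function for every $d\ge1$.
\end{thm*}

A Gabor Schauder basis $\{e^{2\pi\mathrm{i}b\cdot t}g(t-a):(a,b)\in\Lambda\}$ always satisfies $D^+(\Lambda)\le1$~\cite{DH}. It was conjectured that in fact $D^-(\Lambda)=D^+(\Lambda)=1$, see~\cite{CDH,DH,Heil}. Translates form a Gabor system with $b=0$, so this conjecture fails as well.

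\begin{cor*}[D]
For every $d\geq1$ there is a Gabor Schauder basis for $L^2(\R^d)$ with $D^+(\Lambda)=0$.
\end{cor*}

The method also applies to the spectral subspaces
$PW_\Sigma=\{f\in L^2(\R):\hat f=0\text{ a.e.\ outside }\Sigma\}$.

\begin{thm*}[E]
Let $\Sigma_0\subseteq\R$ have finite positive measure and let $\varepsilon>0$. There exist a set $\Sigma$ with $|\Sigma\triangle\Sigma_0|<\varepsilon$ and a sparse sequence $(\lambda_n)$ such that the reproducing kernels at the points $\lambda_n$ form a Schauder basis for $PW_\Sigma$.
\end{thm*}

If $(\phi_n)$ is the dual basis, then $\phi_n(\lambda_m)=\delta_{mn}$, and every $f\in PW_\Sigma$ is the sum of its interpolation series $\sum_nf(\lambda_n)\phi_n$, although the nodes have density zero.

We now compare these results with earlier work.

\medskip
\textbf{Translates in $L^p$.} There is no Schauder basis of translates in $L^1(\R)$, and no unconditional one in any $L^p(\R)$~\cite{OZ,OSSZ,FOSZ}. On the other hand, separated translates can be complete for every $1<p<\infty$~\cite{AO,Ole,OU}. Freeman, Odell, Schlumprecht and Zs\'ak~\cite{FOSZ} constructed unconditional Schauder \emph{frames} of translates for $p>2$. The closest result that we know is due to Lev and Tselishchev~\cite{LT}, who constructed Schauder frames of separated translates for $p>(1+\sqrt5)/2$. A Schauder frame gives convergent expansions, but the coefficients need not be unique. Theorem~C gives bases in the same range of $p$. To our knowledge, no Schauder basis of translates was previously known in any $L^p(\R)$.

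\textbf{Density theorems.} Necessary density conditions are usually derived from a uniform localization of the reproducing kernel~\cite{FGHKR}. Gr\"ochenig and Klotz~\cite{GK} obtained this localization for spectral subspaces of elliptic operators by moving the problem to the boundary of a compactification of $\R^d$. There the operator is replaced by limit operators with constant coefficients. They compute with these and carry the result back by compactness.

\textbf{Methods.} Limits at infinity appear here, as they do in~\cite{GK}, but in the opposite direction. We first choose the behavior at infinity, and then build a generator that has this behavior. No theorem of~\cite{GK} is needed for this.

\emph{Limit operators and the Bohr compactification.} Along suitable subspaces that escape to infinity, finitely many rationally independent translations converge to multiplications by prescribed signs. The signs are points of the Bohr compactification, whereas the Higson compactification appears in~\cite{GK}. The proof is Calder\'on's averaging argument~\cite{Cal}.

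\emph{Creating and removing linear relations.} If $\hat g$ is multiplied by rapidly oscillating factors that nearly vanish on small sets, then $g$ is approximately reproduced by its distant translates. This device is known from the work on completeness and Schauder frames, see~\cite{NO,LT}. It creates many approximate linear relations, and these are incompatible with a basis. The new step is to add a second small term to the generator, whose limit operators remove the unwanted relations and keep the useful one.

\emph{Conditional bases.} As in Bourgain's construction~\cite{Bou}, a given vector is absorbed by a long block of basis vectors, each of which carries a small part of it. Orthogonal blocks would force large changes of $g$. We use conditional blocks made from weighted Haar functions, a type of basis that goes back to Olevskii~\cite{Ole72}.

Each step of the construction follows the scheme
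\[
\text{conditional basis}\ \Longrightarrow\ \text{model at infinity}\ \Longrightarrow\ \text{block of translates}.
\]

Section~2 collects the tools. Section~3 states an extension theorem and derives Theorem~C from it. The extension theorem is proved in Sections~4 and~5. Section~6 treats Paley-Wiener spaces, and Section~7 lists what remains open. Two standard facts are proved in the appendix.

\section{Preliminaries}

\subsection{Notation}
Throughout, $1<p<\infty$ and $1/p+1/p'=1$. Unit coordinate vectors are denoted by $\delta_i$, and $\oplus_p$ is the $\ell^p$-sum. In Sections~3--5 the scalars are real. This is no restriction, because a basis for real $L^p$ is also a basis for complex $L^p$.

\subsection{Bases and translates}
The \emph{basis constant} of a linearly independent sequence is the supremum of the norms of the partial sum projections on its span. A sequence with dense span and finite basis constant is a Schauder basis~\cite{AK}. The next two lemmas are well known, see the appendix.

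\begin{lem}\label{cyclic}
The translates of a non-zero $g\in C_c^\infty(\R)$ span a dense subspace of $L^p(\R)$.
\end{lem}

\begin{lem}\label{pel}
Let $G\subseteq\R$ be measurable and let $Q$ be a bounded projection on $L^p(G)$. Assume that $Q\chi_\Delta=\chi_\Delta Q=0$ for some non-degenerate interval $\Delta\subseteq G$. Then $\ker Q$ has a Schauder basis whose constant is bounded in terms of $\|Q\|$ and $p$.
\end{lem}

\subsection{A conditional basis}
Let $0<\gamma<1$ and $K=2^k$. Let $\cD$ be the set of the $K-1$ dyadic intervals $D\subseteq\{1,\dots,K\}$ with $|D|\ge2$ elements, and let $D^\pm$ be the two halves of $D$. For a real or complex vector $\beta=(\beta_i)_{i\le K}$ set
\[
w_0(\beta)=K^{\gamma-1}\sum_{i=1}^K\beta_i,\qquad
w_D(\beta)=|D|^{\gamma-1}\Big(\sum_{i\in D^-}\beta_i-\sum_{i\in D^+}\beta_i\Big).
\]
These are weighted Haar coefficients, so $\beta\mapsto(w_0,(w_D)_{D\in\cD})$ is a linear bijection. We define
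\[
\|\beta\|_*^p=|w_0(\beta)|^p+\sum_{D\in\cD}|w_D(\beta)|^p .
\]

\begin{lem}\label{haar}
There is a constant $C=C(p,\gamma)$, independent of $K$, such that for all $\beta$ and $1\le r\le K$
\[
\|\delta_r\|_*\le C,\qquad |\beta_r|\le C\|\beta\|_*,\qquad \|\beta\chi_{[1,r]}\|_*\le C\|\beta\|_* .
\]
\end{lem}

\begin{proof}
The first inequality is a geometric series. Let $\{r\}=D_0\subset D_1\subset\dots\subset D_k$ be the dyadic intervals containing $r$, and let $m_s$ be the mean of $\beta$ over $D_s$. For $s\ge1$ the mean over either half of $D_s$ differs from $m_s$ by $\pm2^{-s\gamma}w_{D_s}$. Also $m_k=2^{-k\gamma}w_0$. Hence
\[
2^{s\gamma}|m_s|\le2^{(s-k)\gamma}|w_0|+\sum_{l>s}2^{(s-l)\gamma}|w_{D_l}| .
\]
Put $t_s=2^{s\gamma}|m_s|+|w_{D_s}|$, where $w_{D_0}=0$. Young's inequality gives $\|t\|_p\le C\|\beta\|_*$. Since $t_0=|\beta_r|$, the second inequality follows.

Let $\beta'=\beta\chi_{[1,r]}$. If $r\notin D$, then $w_D(\beta')$ equals $0$ or $w_D(\beta)$. The set $D_l\cap[1,r]$ is the union of $D_0$ and some of the intervals $D_s\setminus D_{s-1}$, $1\le s\le l$. Each of these lies in one half of $D_l$, and the sum of $\beta$ over $D_s\setminus D_{s-1}$ has modulus at most $2^{s(1-\gamma)}t_s$. Therefore
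\[
|w_{D_l}(\beta')|\le\sum_{s=0}^l2^{(s-l)(1-\gamma)}t_s .
\]
The same bound with $l=k$ holds for $w_0(\beta')$. A second application of Young's inequality finishes the proof.
\end{proof}

\subsection{Limit operators of translations}
Usually a limit operator of $T$ is a limit of conjugates of $T$ by translations that tend to infinity. We allow more general isometries in place of these translations.

\begin{lem}\label{limit}
Let $\lambda_1,\dots,\lambda_s\in\R$ be linearly independent over $\mathbb Q$. Let $X$ be a measure space with finitely many points, each of finite positive mass, and let $z_1,\dots,z_s:X\to\{\pm1\}$. For all $\varepsilon,\rho>0$ there is a linear isometry $V:L^p(X)\to L^p(\R)$ such that
\[
\|T_{\lambda_\nu}Vy-V(z_\nu y)\|_p\le\varepsilon\|y\|_p\qquad(y\in L^p(X),\ 1\le\nu\le s).
\]
It maps the indicators of the points of $X$ to functions in $C_c^\infty(\rho,\infty)$ with disjoint supports.
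\end{lem}

For each $x\in X$ the map $\lambda_\nu\mapsto z_\nu(x)$ extends to a character of the discrete group $\R$, that is, to a point of the Bohr compactification of the frequency axis.

\begin{proof}
Let $b\in\N$. The numbers $\lambda\cdot k$, $k\in\{1,\dots,b+1\}^s$, are distinct. Choose an open interval $\Delta$ whose translates by these numbers are disjoint and lie in $(\rho,\infty)$. Let $V_0:L^p(X)\to L^p(\Delta)$ be an isometry that maps the indicators of points to disjointly supported functions in $C_c^\infty(\Delta)$. With $z^k=\prod_\nu z_\nu^{k_\nu}$, set
\[
Vy=b^{-s/p}\sum_{k\in\{1,\dots,b\}^s}T_{\lambda\cdot k}V_0(z^ky).
\]
This is an isometry with the required supports. Since $z_\nu^2=1$, all terms of $T_{\lambda_\nu}Vy-V(z_\nu y)$ cancel, except for $2b^{s-1}$ disjointly supported boundary terms. The difference has norm $(2/b)^{1/p}\|y\|_p$, and we take $b$ large.
\end{proof}

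\section{Statement of the Extension Theorem}

The following theorem says that, after a small change of the generator, one block of translates captures a prescribed vector $f$. The rest of the block lies far away and is well complemented.

\begin{thm}\label{ext}
Let $p>(1+\sqrt5)/2$. There is a constant $C_0=C_0(p)$ with the following property. Let $g\in C_c^\infty(\R)$ with $1/2\le\|g\|_p\le2$, let $R\ge1$ and $0<\varepsilon<1$, and let $f\in L^p[-R,R]$ be a unit vector. Then there exist $g'\in C_c^\infty(\R)$, numbers $R'$ and $\lambda_1,\dots,\lambda_s$, a projection $Q$ on $L^p(\{R<|t|\le R'\})$, and vectors $x_1,\dots,x_s$ such that:

(i) $\|g'-g\|_p<\varepsilon$, and $g'=g$ on $[-R,R]$;

(ii) $R<|\lambda_\nu|<R'/2$, and $|\lambda_\nu-\lambda_\mu|>R$ for $\nu\ne\mu$;

(iii) $\|Q\|\le C_0$, and $\ker Q$ has a Schauder basis with constant at most $C_0$;

(iv) $x_1,\dots,x_s$ is a basis for $\R f\oplus\ran Q$ with constant at most $C_0$;

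(v) for all $c\in\R^s$,
\[
\Big\|\sum_\nu c_\nu(T_{\lambda_\nu}g'-x_\nu)\Big\|_p\le\varepsilon\Big\|\sum_\nu c_\nu x_\nu\Big\|_p .
\]
\end{thm}

\begin{proof}[Proof of Theorem C]
Let $g_0\in C_c^\infty(\R)$ with $\|g_0\|_p=1$, and let $0<\varepsilon<1/2$. Put $R_0=1$ and $Y_0=L^p[-1,1]$, and let $(y_{0,l})_{l\ge1}$ be the normalized Haar basis of $Y_0$. Enumerate $\N_0\times\N$ along diagonals as $(\kappa(k),l(k))_{k\ge1}$, that is, as $(0,1),(0,2),(1,1),(0,3),\dots$. Then $\kappa(k)<k$, and for each $\kappa$ the pairs $(\kappa,1),(\kappa,2),\dots$ occur in this order.

In step $k$ apply Theorem~\ref{ext} to $g_{k-1}$, $R_{k-1}$, the vector $f_k=y_{\kappa(k),l(k)}$, and some $\varepsilon_k\le2^{-k}\varepsilon$. This gives $g_k$, $R_k$, $\lambda_{k,\nu}$, $Q_k$ and $x_{k,\nu}$. Put $Z_k=\ran Q_k$ and $Y_k=\ker Q_k$, and let $(y_{k,l})_{l\ge1}$ be a normalized basis of $Y_k$ as in (iii). By (ii), $R_k>2R_{k-1}$ and the numbers $\lambda_{k,\nu}$ form a sparse sequence. By (i), $g_k$ converges in $L^p$ to a smooth function $g$ with $\|g-g_0\|_p<\varepsilon$.

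The $k$-th block is finite and is fixed before $\varepsilon_{k+1},\varepsilon_{k+2},\dots$ are chosen. We may therefore let these numbers decrease so fast that
\begin{equation}\label{pert}
\Big\|\sum_\nu c_\nu(T_{\lambda_{k,\nu}}g-x_{k,\nu})\Big\|_p\le2\varepsilon_k\Big\|\sum_\nu c_\nu x_{k,\nu}\Big\|_p
\qquad\text{for all $k$ and $c$.}
\end{equation}

Up to an equivalence of norms that depends only on $C_0$, the space $L^p(\R)$ is the $\ell^p$-sum of all $Y_\kappa$ and all $Z_\kappa$. The spaces $F_k=\R f_k\oplus Z_k$ thus have dense span. The natural projection onto $F_1\oplus\dots\oplus F_k$ acts on each $Y_\kappa$ as a partial sum projection of its basis, and on each $Z_\kappa$ as $0$ or the identity. Its norm is therefore at most some $C_1=C_1(p)$. By (iv), the vectors $x_{k,\nu}$ in lexicographic order form a Schauder basis for $L^p(\R)$.

The projection onto a single $F_k$ has norm at most $2C_1$. By \eqref{pert}, the map $x_{k,\nu}\mapsto T_{\lambda_{k,\nu}}g$ extends to an operator $S$ with
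\[
\|S-\mathrm{Id}\|\le4C_1\sum_k\varepsilon_k\le4C_1\varepsilon .
\]
For small $\varepsilon$ the operator $S$ is invertible, and so $(T_{\lambda_{k,\nu}}g)$ is a Schauder basis. Since $g_0$ was arbitrary and generators may be multiplied by non-zero constants, the generators are dense.

Finally, by Fubini's theorem a tensor product of bounded operators on $L^p$-spaces is bounded by the product of their norms. Hence tensor products of bases, in the square ordering of~\cite{GG}, are bases. By induction on $d$ we obtain a basis for $L^p(\R^d)$ that consists of translates of $g\otimes\dots\otimes g$.
\end{proof}

\section{The Model at Infinity}

We fix the data of Theorem~\ref{ext}. In this section we define the operator to which the block of translates will be asymptotic, and we prove its basis properties.

\subsection{Parameters}
Choose $\gamma=\gamma(p)\in(0,1/2)$ so small that
\begin{equation}\label{gamma}
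\begin{gathered}
1+p(1-\gamma)<p^2(1-2\gamma),\\
1/p'<1-2\gamma,\qquad 1+p(1-\gamma)<2p(1-2\gamma).
\end{gathered}
\end{equation}
This is possible because $1+p<p^2$. Put $L=\lceil2/\gamma\rceil$, and fix an even $\varphi\in C_c^\infty(-1,1)$ with $0\le\varphi\le\varphi(0)=1$. By Lemma~\ref{cyclic} there is a function
\begin{equation}\label{f0}
f_0=\sum_{j=1}^Ja_jT_{\xi_j}g\qquad\text{with}\qquad\|f-f_0\|_p<\varepsil on/2 .
\end{equation}

From now on $K\to\infty$ through powers of $2$. Constants $C$ depend only on $p$. The symbols $\lesssim$ and $o(1)$ may depend on all the data fixed so far, but they are uniform in the coefficient vectors $c$ below. Set
\[
N=\lceil K^{p(1-2\gamma)}\rceil,\qquad n=\lceil(\|a\|_p\|\varphi\|_p)^{-p}K^{p(1-\gamma)}\rceil .
\]
Then $N/n\lesssim K^{-p\gamma}$, so we may assume that $LN\le n$. By \eqref{gamma},
\begin{equation}\label{small}
KnN^{-p}\to0,\qquad K^{1/p'}N^{-1/p}\to0,\qquad KnN^{-2}\to0 .
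\end{equation}

\subsection{An approximate linear relation}
Define sequences $u$ and $h$ on $\Z$ by
\[
u=\Big(\delta_0-\frac1N\sum_{m=1}^N\delta_m\Big)^{*L}=\delta_0-h .
\]
Then $h$ is supported in $[1,n]$, so $u(0)=1$. The binomial formula gives
\begin{equation}\label{hnorm}
\|h\|_r\le2^LN^{1/r-1}\qquad(1\le r\le\infty).
\end{equation}
Let $\sigma(m)=\varphi(m/n)$ for $m\ne0$, let $\sigma(0)=0$, and put $\eta=u*(\sigma+\delta_0)$. Each factor of $u$ is an average of differences $\delta_0-\delta_m$ with $1\le m\le N$. Therefore $\|\eta\|_\infty\le(N/n)^L\|\varphi^{(L)}\|_\infty\lesssim K^{-2p}$. Since $\eta$ is supported in $[-n,2n]$ and $p>3/2$, we obtain
\begin{equation}\label{rel}
u*\sigma=\eta-u,\qquad\|\eta\|_p\lesssim K^{1-2p}\le K^{-2}.
\end{equation}

For a sequence $x$ supported in $\{0<|m|\le n\}$, define $Hx$ by
\begin{equation}\label{defH}
u*x=(u*x)(0)\,u+(x-Hx).
\end{equation}
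Explicitly, $Hx(0)=0$, and $Hx(m)=(h*x)(m)+(h*x)(0)h(m)$ for $m\ne0$. Thus $Hx$ is supported in $\{0<|m|\le2n\}$, and by \eqref{hnorm}
\begin{equation}\label{Hb}
\|Hx\|_r\le C\|x\|_r\quad(1\le r\le\infty),\qquad\|H\delta_m\|_\infty\le C/N .
\end{equation}

\subsection{The model operator}
The block will be indexed by
\[
I=\{(i,j,m):1\le i\le K,\ 1\le j\le J,\ 0<|m|\le n\},
\]
in lexicographic order. Let $\tilde I\supset I$ be the same set with $2n$ in place of $n$. For $c\in\R^I$ we write $c_i=(c_{ijm})_{j,m}$ and $c_{ij}=(c_{ijm})_m$. The operator $H$ acts on each $c_{ij}$ separately, so that $Hc\in\R^{\tilde I}$.

Put
\[
\zeta=(\|a\|_p\|\sigma\|_p)^{-1},\qquad\psi=(-\zeta a_j\sigma(m))_{j,m}.
\]
Since $\|\sigma\|_p^p/n\to\|\varphi\|_p^p$, we have
\begin{equation}\label{zeta}
\zeta=(1+o(1))K^{\gamma-1},\qquad\|\psi\|_p=1,\qquad\|\psi\|_\infty\lesssim n^{-1/p}.
\end{equation}
Note that $\psi$ is even in $m$. Let $\psi^*=|\psi|^{p-1}\sgn\psi$, so that $\langle\psi,\psi^*\rangle=\|\psi^*\|_{p'}=1$. We split every $c\in\R^I$ as
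\[
c_i=\beta_i\psi+c_i^\perp,\qquad\beta_i=\langle c_i,\psi^*\rangle,
\]
and we set $\tn c=\|\beta\|_*+\|c^\perp\|_p$.

Let $\Omega$ be the disjoint union of $\tilde I$ and $\cD$. Define
\begin{align*}
Bc&=\big(Hc^\perp,\ (w_D(\beta))_{D\in\cD}\big)\in\ell^p(\Omega),\\
Ac&=\big(w_0(\beta),\ \|g\|_p\,(c^\perp-Hc^\perp),\ Bc\big)\in\R\oplus_p\ell^p(\tilde I)\oplus_p\ell^p(\Omega).
\end{align*}

\begin{prop}\label{model}
(i) $C^{-1}\tn c\le\|Ac\|\le C\tn c$.

(ii) The vectors $A\delta_\nu$, $\nu\in I$, have basis constant at most $C$.

(iii) $\ran A=\R\oplus Z$, where $Z$ is the range of a projection of norm at most $C$ on $\ell^p(\tilde I)\oplus_p\ell^p(\Omega)$.
\end{prop}

\begin{proof}
(i) We have
\[
\|Ac\|^p=\|\beta\|_*^p+\|g\|_p^p\|c^\perp-Hc^\perp\|_p^p+\|Hc^\perp\|_p^p .
\]
Now use \eqref{Hb}, the triangle inequality, and $1/2\le\|g\|_p\le2$.

(ii) A partial sum of $c$ has the form $c'+c''$, where $c'=(c_1,\dots,c_{r-1},0,\dots,0)$ and $c''$ keeps only some coordinates of $c_r$. Lemma~\ref{haar} gives $\tn{c'}\le C\tn c$ and
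\[
\tn{c''}\le C\|c''\|_p\le C\|c_r\|_p\le C(|\beta_r|+\|c_r^\perp\|_p)\le C\tn c .
\]
The assertion follows from (i).

(iii) The quantities $w_0(\beta)$, $(w_D(\beta))_D$ and $c^\perp$ vary independently. Hence $\ran A=\R\oplus Z$ with
\[
Z=\big\{(\|g\|_p(y-Hy),\,Hy,\,w):y\in\R^I,\ y=y^\perp,\ w\in\R^{\cD}\big\}.
\]
Given $(x,x',w)\in\R^{\tilde I}\times\R^{\tilde I}\times\R^{\cD}$, put $y=\big((x/\|g\|_p+x')|_I\big)^\perp$. Sending $(x,x',w)$ to the element of $Z$ with parameters $y$ and $w$ defines the required projection.
\end{proof}

\section{Proof of the Extension Theorem}

The new generator is a sum of two terms. The first produces the first two components of $A$, and the second produces $B$.

\subsection{The first term}
Choose $\rho\ge\max(R,|\xi_1|,\dots,|\xi_J|)$ so that $g$ and all $T_{\xi_j}g$ are supported in $[-\rho,\rho]$. Let $\Gamma=\{-2n,\dots,2n\}^{KJ}$. Choose $M=(M_{ij})\in\R^{KJ}$ such that the numbers $M\cdot k$, $k\in\Gamma$, are more than $4\rho$ apart. Set
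\[
U(k)=\prod_{i,j}u(k_{ij}),\qquad\tilde g=\sum_{k\in\Gamma}U(k)T_{M\cdot k}g,\qquad\lambda^0_{ijm}=\xi_j+mM_{ij}.
\]
The functions $T_{\lambda_\nu^0}g$, $\nu\in\tilde I$, have disjoint supports outside $[-\rho,\rho]$. So $V_1\delta_\nu=T_{\lambda_\nu^0}g/\|g\|_p$ defines an isometry $V_1:\ell^p(\tilde I)\to L^p(\R)$.

\begin{lem}\label{first}
We have $\tilde g=g$ on $[-\rho,\rho]$, $\|\tilde g-g\|_p=o(1)$, and
\[
\Big\|\sum_{\nu\in I}c_\nu T_{\lambda_\nu^0}\tilde g-w_0(\beta)f_0-\|g\|_pV_1(c^\perp-Hc^\perp)\Big\|_p\le o(1)\tn c .
\]
\end{lem}

\begin{proof}
Define $\tau>0$ by $\tau^p=(1+2^{p-1}\|h\|_p^p)^{KJ}-1$. By \eqref{hnorm} we have $K\|h\|_p^p\lesssim KN^{1-p}\le KnN^{-p}$, so $\tau=o(1)$ by \eqref{small}. The first two assertions follow from $U(0)=1$ and
\[
\|U-\delta_0\|_p^p=(1+\|h\|_p^p)^{KJ}-1\le\tau^p .
\]

\textbf{Step 1: Reduction to the coordinate axes of $\Gamma$.} Let $U_{ij}(k)$ be the product defining $U(k)$ with the factor $u(k_{ij})$ omitted. Then
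\[
\sum_{\nu\in I}c_\nu T_{\lambda^0_\nu}\tilde g=\sum_{k\in\Gamma}T_{M\cdot k}\Phi(k),\qquad
\Phi(k)=\sum_{i,j}(u*c_{ij})(k_{ij})\,U_{ij}(k)\,T_{\xi_j}g ,
\]
and the functions $T_{M\cdot k}\Phi(k)$ have disjoint supports. Put
\[
v=c-Hc,\qquad F=\sum_{i,j}(u*c_{ij})(0)\,T_{\xi_j}g .
\]
By \eqref{defH},
\[
\Phi(k)=U(k)F+\Psi(k),\qquad\Psi(k)=\sum_{i,j}v_{ij}(k_{ij})\,U_{ij}(k)\,T_{\xi_j}g .
\]
Let $r(k)$ be the number of non-zero coordinates of $k$. Since $v_{ij}(0)=0$, the sum $\Psi(k)$ has at most $r(k)$ non-zero terms. In particular $\Psi(0)=0$, and the terms $T_{M\cdot k}\Psi(k)$ with $r(k)=1$ add up to $\|g\|_pV_1v$. For the others, H\"older's inequality and $r\le2^{r-1}$ give
\begin{align*}
\sum_{r(k)\ge2}\|\Psi(k)\|_p^p
&\le\|g\|_p^p\sum_{i,j}\sum_{r(k)\ge2}2^{(p-1)(r(k)-1)}|v_{ij}(k_{ij})|^p|U_{ij}(k)|^p\\
&\le\|g\|_p^p\,\tau^p\,\|v\|_p^p .
\end{align*}
In the last step we used that, in every non-zero term, $r(k)-1\geq1$ is the number of non-zero coordinates other than $k_{ij}$. Consequently
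\begin{equation}\label{axes}
\Big\|\sum_{\nu\in I}c_\nu T_{\lambda_\nu^0}\tilde g-F-\|g\|_pV_1v\Big\|_p\le\tau\big(\|F\|_p+2\|v\|_p\big).
\end{equation}

\textbf{Step 2: Computation of $F$ and $v$.} Both depend linearly on $c$. The part $c^\perp$ contributes $c^\perp-Hc^\perp$ to $v$. Since $|(u*c^\perp_{ij})(0)|\le\|h\|_{p'}\|c_{ij}^\perp\|_p$, its contribution to $F$ has norm
\[
\lesssim N^{-1/p}K^{1/p'}\|c^\perp\|_p\le o(1)\tn c .
\]

For the part $(\beta_i\psi)_i$, relation \eqref{rel} gives $u*(\beta_i\psi_j)=\zeta\beta_ia_j(u-\eta)$. By \eqref{zeta}, its contribution to $F$ is
\[
\zeta(1-\eta(0))\Big(\sum_i\beta_i\Big)f_0=(1+o(1))\,w_0(\beta)f_0 .
\]
Its contribution to $v_{ij}$ is $\zeta\beta_ia_j(\eta(0)u-\eta)$. The total $\ell^p$-norm of these sequences is $\lesssim K^{1/p}\|\eta\|_p\|\beta\|_\infty\le o(1)\tn c$, by \eqref{rel} and Lemma~\ref{haar}. Thus
\[
\|F-w_0(\beta)f_0\|_p+\|v-(c^\perp-Hc^\perp)\|_p\le o(1)\tn c .
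\]
In particular $\|F\|_p+\|v\|_p\lesssim\tn c$, and the lemma follows from \eqref{axes}.
\end{proof}

\subsection{The second term}
To apply Lemma~\ref{limit}, we must replace the columns of $B$ by functions that all have the same modulus. We round the entries of $B$ at random.

\begin{lem}\label{second}
There exist a measure space $X$ as in Lemma~\ref{limit}, a function $y\in L^p(X)$, signs $z_\nu:X\to\{\pm1\}$ for $\nu\in I$, and an isometry $\iota:\ell^p(\Omega)\to L^p(X)$ that maps the unit vectors to indicators of disjoint sets, such that
\[
\|y\|_p=o(1),\qquad\Big\|\sum_{\nu\in I}c_\nu z_\nu y-\iota Bc\Big\|_p\le o(1)\tn c .
\]
\end{lem}

\begin{proof}
\textbf{Step 1: The entries of $B$.} Write $(Bc)(\omega)=\sum_\nu b_{\omega\nu}c_\nu$. Row $\omega$ involves only the $c_i$ with $i\in D_\omega$, where $D_\omega=\{i\}$ for $\omega=(i,j,m)\in\tilde I$, and $D_\omega=D$ for $\omega=D\in\cD$. By \eqref{Hb} and \eqref{zeta},
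\begin{align*}
|b_{\omega\nu}|&\le C/N+C\|\psi^*\|_\infty\|\psi\|_\infty\lesssim1/N&&(\omega\in\tilde I),\\
|b_{D\nu}|&\le|D|^{\gamma-1}\|\psi^*\|_\infty\lesssim|D|^{-1/2}n^{-1/p'}&&(D\in\cD).
\end{align*}
Let $y(\omega)>0$ denote these upper bounds, with the implied constants included. Since $|\tilde I|\lesssim Kn$, $|\cD|<K$ and $N\le n$,
\begin{equation}\label{Theta}
\Theta^p:=\sum_{\omega\in\Omega}y(\omega)^p|D_\omega|^{p/2}\lesssim KnN^{-p}+Kn^{1-p}\lesssim KnN^{-p}.
\end{equation}

\textbf{Step 2: The signs.} For each $\omega$ we define a random vector $z\in\{\pm1\}^I$. The following coordinates are independent:
\begin{itemize}
\item for $i\in D_\omega$, all $z_\nu$ with $\nu=(i,j,m)$, with mean $b_{\omega\nu}/y(\omega)$;
\item for $i\notin D_\omega$, all $z_{ijm}$ with $m>0$, with mean $0$.
\end{itemize}
For $i\notin D_\omega$ and $m>0$ we put $z_{i,j,-m}=-z_{ijm}$. Because $\psi$ is even in $m$, the coefficients $\beta_i$ with $i\notin D_\omega$ drop out:
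\begin{multline*}
\sum_\nu c_\nu z_\nu-\frac{(Bc)(\omega)}{y(\omega)}
=\sum_{i\in D_\omega}\sum_{j,m}c_{ijm}(z_{ijm}-\E z_{ijm})\\
+\sum_{i\notin D_\omega}\sum_{j,\,m>0}(c^\perp_{ijm}-c^\perp_{i,j,-m})z_{ijm}.
\end{multline*}
The summands are independent and have mean zero. By symmetrization, Khintchine's inequality and Lemma~\ref{haar}, the $L^p$-norm of the sum is at most
\[
C\big(\|c^\perp\|_2+|D_\omega|^{1/2}\|\beta\|_\infty\|\psi\|_2\big)\le C\kappa\,|D_\omega|^{1/2}\tn c ,
\]
where $\kappa=\max(1,|I|^{1/2-1/p})$.

\textbf{Step 3: The measure space.} Let $X=\Omega\times\{\pm1\}^I$, where the fiber over $\omega$ carries the probability distribution of Step~2. Discard the points of mass zero. Let $z_\nu$ be the coordinate functions, and let $\iota$ regard a function on $\Omega$, in particular $y$, as a function on $X$. Summing over $\omega$ gives
\[
\|y\|_p\le\Theta,\qquad\Big\|\sum_\nu c_\nu z_\nu y-\iota Bc\Big\|_p\le C\kappa\Theta\tn c .
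\]
By \eqref{Theta}, $\kappa\Theta\lesssim(KnN^{-p})^{1/p}$ for $p\le2$, and $\kappa\Theta\lesssim(KnN^{-2})^{1/2}$ for $p>2$. In both cases $\Theta\le\kappa\Theta\to0$ by \eqref{small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ext}]
By Proposition~\ref{model}(i) we can fix $K$ so large that $\|\tilde g-g\|_p+\|y\|_p<\varepsilon$ and the errors in Lemmas~\ref{first} and~\ref{second} add up to at most $\frac\varepsilon4\|Ac\|$. The set $I$ is now fixed and finite, so $\|c\|_1$ is bounded by a fixed multiple of $\|Ac\|$.

The numbers $\lambda_\nu^0$ are more than $2\rho$ apart and have modulus larger than $3\rho$. Replace them by nearby numbers $\lambda_\nu$, $\nu\in I$, that keep these two properties and are linearly independent over $\mathbb Q$. Since translation is continuous in $L^p$, we can arrange that $\sum c_\nu T_{\lambda_\nu^0}\tilde g$ changes by at most $\frac\varepsilon8\|Ac\|$.

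Lemma~\ref{limit} now provides an isometry $V_2:L^p(X)\to L^p(\R)$ with
\[
\Big\|\sum_\nu c_\nu T_{\lambda_\nu}V_2y-V_2\Big(\sum_\nu c_\nu z_\nu y\Big)\Big\|_p\le\frac\varepsilon8\|Ac\| .
\]
We take its range to be supported to the right of $\rho$ and of the supports of all $V_1\delta_\nu$. Then
\[
W(t,x,x')=tf+V_1x+V_2\iota x'
\]
is an isometry of $\R\oplus_p\ell^p(\tilde I)\oplus_p\ell^p(\Omega)$ into $L^p(\R)$. We set
\[
g'=\tilde g+V_2y,\qquad x_\nu=WA\delta_\nu\quad(\nu\in I).
\]

Assertion (i) is clear. By \eqref{f0}, replacing $f_0$ with $f$ in Lemma~\ref{first} costs at most $\frac\varepsilon2|w_0(\beta)|\le\frac\varepsilon2\|Ac\|$. The four errors add up to $\varepsilon\|Ac\|=\varepsilon\|\sum c_\nu x_\nu\|_p$, which proves (v).

Let $\mathcal B$ be the family of the functions $V_1\delta_\nu$, $\nu\in\tilde I$, and $V_2\iota\delta_\omega$, $\omega\in\Omega$. They are normalized and have disjoint supports. Choose $R'>2\max|\lambda_\nu|$ so large that $\{R<|t|\le R'\}$ contains all these supports and a further interval disjoint from them. Then (ii) holds. The operator
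\[
x\mapsto\sum_{b\in\mathcal B}\langle x,|b|^{p-1}\sgn b\rangle\,b
\]
is a projection of norm one onto the span of $\mathcal B$. We compose it with the projection of Proposition~\ref{model}(iii), transported by $W$, and obtain a projection $Q$ onto $W(0\oplus Z)$ with $\|Q\|\le C$. Now (iii) follows from Lemma~\ref{pel}, and (iv) follows from Proposition~\ref{model}.
\end{proof}

\section{Bases of Reproducing Kernels}

For Theorem~E the Fourier transform of the generator must remain an indicator function, so we work on the frequency axis. In this section the scalars are complex, $p=2$ and $\gamma=1/4$. We write $e_\lambda(t)=e^{2\pi\mathrm{i}\lambda t}$, $\T=\R/\Z$, and $\|\cdot\|_\Sigma$ for the norm of $L^2(\Sigma)$. A trigonometric polynomial is a finite linear combination of the $e_\lambda$, $\lambda\in\R$. The reproducing kernel of $PW_\Sigma$ at $\lambda$ has Fourier transform $\chi_\Sigma\overline{e_\lambda}$, so it suffices to construct a Schauder basis $(e_{\lambda_n})$ for $L^2(\Sigma)$.

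\subsection{One step}

\begin{prop}\label{pw}
Let $0<|\Sigma|<\infty$ and $\varepsilon,R>0$. Let $\cV$ be a finite-dimensional space of trigonometric polynomials, and let $f\in\cV$ with $\|f\|_\Sigma=1$. Then there exist
\begin{itemize}
\item a set $\Sigma'$ with $|\Sigma'\triangle\Sigma|<\varepsilon$,
\item numbers $\lambda_1,\dots,\lambda_s\notin[-R,R]$ that are more than $R$ apart,
\item a Euclidean norm $\cN$ on $\C^s$ for which the unit vectors have basis constant at most an absolute constant,
\item a linear functional $\ell$ on $(\C^s,\cN)$ with $1/2\le\|\ell\|\le1$,
\end{itemize}
such that for all non-zero $(h,c)\in\cV\times\C^s$
\begin{equation}\label{form}
1-\varepsilon\le\frac{\|h+\sum_\nu c_\nu e_{\lambda_\nu}\|_{\Sigma'}^2}{\|h+\ell(c)f\|_\Sigma^2+\cN(c)^2}\le1+\varepsilon .
\end{equation}
\end{prop}

\begin{proof}
After a dilation we may assume that $|\Sigma|=1$. Every complex number of modulus at most $2r$ is a sum of two numbers of modulus $r$. Allowing repeated frequencies, we can therefore write $f=\sum_{j=1}^Ja_je_{\xi_j}$ with all $|a_j|$ equal. Put $\alpha=a/\|a\|_2$.

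\textbf{Step 1: The model.} For $x\in(\C^J)^K$ write $x_i=\beta_i\alpha+x_i^\perp$ with $x_i^\perp\perp\alpha$, and set $q(x)=\|\beta\|_*^2+\|x^\perp\|_2^2$. Let $E\subset\T$ be an arc of measure $\vartheta=\|a\|_2^2K^{-3/2}$, so that $K\vartheta\to0$. Define $I$ as in Section~4, but now with a free parameter $n$. The error terms below are uniform in $n$. For $c\in\C^I$ put $P_{ij}=\sum_mc_{ijm}e_m$, regard $P$ as a map from $\T$ to $(\C^J)^K$, and set
\[
\cN(c)^2=\int_{\T\setminus E}\|P\|_2^2+\int_Eq(P),\qquad\ell(c)=-\vartheta^{-1/2}\int_Ew_0(\beta(P)).
\]
By Lemma~\ref{haar}, the truncations in $i$ are uniformly bounded for $\cN$, and $\cN(c)$ is comparable to $\|c\|_2$ when only one $c_i$ is non-zero. As in Proposition~\ref{model}(ii), the basis constant is at most $C$. It also follows that $\|c\|_2^2\le CK\cN(c)^2$.

The Cauchy--Schwarz inequality gives $\|\ell\|\le1$. For the mean zero functions $P_{ij}=\alpha_j(\chi_E-\vartheta)$ the formulas above give
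\[
|\ell|^2=\vartheta(1-\vartheta)^2K^{1/2},\qquad\cN^2=|\ell|^2+K\vartheta^2(1-\vartheta).
\]
For large $K$ we can thus choose $n$ such that their Fourier partial sums show $\|\ell\|\ge1/2$. Since $\|\ell\|\le1$, the denominator in \eqref{form} is comparable to $(\|h\|_\Sigma+\cN(c))^2$.

\textbf{Step 2: Removing a set.} Let the $M_{ij}$ be the powers $b,b^2,\dots,b^{KJ}$ of a large integer $b$, and put
\[
\lambda_{ijm}=\xi_j+mM_{ij},\qquad\Sigma^-=\{t\in\Sigma:M_{ij}t\bmod1\notin E\text{ for all }i,j\}.
\]
For $\phi\in L^1(\Sigma)$ and Riemann integrable $\Psi$ on $\T^{KJ}$ we have
\[
\int_\Sigma\phi(t)\Psi(Mt)\,dt\to\int_\Sigma\phi\int_{\T^{KJ}}\Psi\qquad(b\to\infty).
\]
For characters $\Psi$ this is the Riemann--Lebesgue lemma, and the general case follows by approximation. Hence $|\Sigma^-|\to(1-\vartheta)^{KJ}=1-o(1)$. Also, the quadratic form $\|h+\sum c_\nu e_{\lambda_\nu}\|^2_{\Sigma^-}$ on the finite-dimensional space $\cV\times\C^I$ converges to
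\begin{equation}\label{limform}
(1-\vartheta)^{KJ}\Big(\Big\|h+\sum_{i,j}(\E P_{ij})e_{\xi_j}\Big\|_\Sigma^2+\sum_{i,j}\Var P_{ij}\Big),
\end{equation}
where mean and variance refer to the uniform distribution on $\T\setminus E$.

Since $\int_\T P_{ij}=0$, we have $\E P_{ij}=-(1-\vartheta)^{-1}\int_EP_{ij}$. Moreover $\|a\|_2^{-1}\sum_i\beta_i=\vartheta^{-1/2}w_0(\beta)$ and $\sum_{i,j}|\int_EP_{ij}^\perp|\le(KJ\vartheta)^{1/2}\cN(c)$. Therefore
\[
\Big\|\sum_{i,j}(\E P_{ij})e_{\xi_j}-\ell(c)f\Big\|_\Sigma\le o(1)\cN(c).
\]
The sum of the variances differs from $\int_{\T\setminus E}\|P\|_2^2$ by at most $C\vartheta\|c\|_2^2\le o(1)\cN(c)^2$. So \eqref{limform} equals
\begin{equation}\label{removed}
\|h+\ell(c)f\|_\Sigma^2+\int_{\T\setminus E}\|P\|_2^2+o(1)\big(\|h\|_\Sigma+\cN(c)\big)^2 .
\end{equation}

\textbf{Step 3: Adding a set.} The form $q$ is a positive combination of forms $|\sum x_{ij}z_{ij}|^2$ with all $|z_{ij}|=1$. This is clear for $|w_0(\beta)|^2$. For $\sum_{|D|=2^l}|w_D(\beta)|^2$, average $|\sum_{|D|=2^l}\pm w_D(\beta)|^2$ over all signs. For $\|x^\perp\|_2^2$, use the orthonormal basis $(\alpha_je^{2\pi\mathrm{i}jr/J})_j$, $0<r<J$, of $\alpha^\perp$ and average over signs indexed by $i$. Consequently
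\[
\int_Eq(P)=\int\Big|\sum_\nu c_\nu z_\nu\Big|^2\,d\mu(z)
\]
for a positive measure $\mu$ on the torus $\{z\in\C^I:|z_\nu|=1\}$. Taking $c=\delta_\nu$ shows that $\mu$ has mass at most $C\vartheta$.

Keep $\Sigma^-$ fixed, and move the $\lambda_\nu$ slightly so that they become linearly independent over $\mathbb Q$. This changes the form on $\Sigma^-$ as little as we wish. The torus is now a quotient of the Bohr compactification, and by the Kronecker--Weyl theorem the curve $t\mapsto(e_{\lambda_\nu}(t))_\nu$ spends infinite time in each of its non-empty open subsets. Approximating $\mu$ by finitely many atoms, we find a set $\Sigma^+$, disjoint from $\Sigma$ and of measure at most $C\vartheta$, for which the form $\|\sum c_\nu e_{\lambda_\nu}\|^2_{\Sigma^+}$ is as close to $\int_Eq(P)$ as we wish. Since $\cV$ is finite-dimensional,
\[
\|h\|_{\Sigma^+}\le C\vartheta^{1/2}\|h\|_\infty\le o(1)\|h\|_\Sigma\qquad(h\in\cV).
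\]
Together with \eqref{removed}, this proves \eqref{form} for $\Sigma'=\Sigma^-\cup\Sigma^+$. The choices are made in the order $K$, $n$, $b$, the perturbed $\lambda_\nu$, and $\Sigma^+$.
\end{proof}

\subsection{Proof of Theorem E}
We may assume that $\varepsilon<\min(1/2,|\Sigma_0|)$. Put $\varepsilon_k=2^{-k}\varepsilon$. Let $(h_k)$ list the exponentials with rational frequencies, each infinitely often. Let $\mathcal W_k$ denote the span of the first $k$ blocks, with $\mathcal W_0=\{0\}$.

In step $k$ let $f_k$ be the normalized component of $h_k$ orthogonal to $\mathcal W_{k-1}$ in $L^2(\Sigma_{k-1})$. If $h_k\in\mathcal W_{k-1}$, skip the step. Apply Proposition~\ref{pw} to $\Sigma_{k-1}$, $f_k$, $\varepsilon_k$, and $\cV=\mathcal W_{k-1}+\mathrm{span}(h_1,\dots,h_k)$. Take $R$ larger than $k$ and than twice the moduli of all earlier frequencies. We obtain $\Sigma_k$, $\cN_k$, $\ell_k$ and the $k$-th block. The frequencies form a sparse sequence, and the sets $\Sigma_k$ converge in measure to a set $\Sigma$ with $|\Sigma\triangle\Sigma_0|<\varepsilon$.

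For $h\in\mathcal W_{k-1}$ the denominator in \eqref{form} equals $\|h\|^2_{\Sigma_{k-1}}+|\ell_k(c)|^2+\cN_k(c)^2$. By induction and passage to the limit, a finite combination with coefficients $c^{(k)}$ in the $k$-th block has squared norm in $L^2(\Sigma)$ comparable to $\sum_k\cN_k(c^{(k)})^2$, with absolute constants. So the whole sequence has a finite basis constant.

Let $d_k(h)$ be the distance from $h$ to $\mathcal W_k$ in $L^2(\Sigma_k)$. For $j\le k$, \eqref{form} with $c=0$ gives $d_k(h_j)^2\le(1+\varepsilon_k)d_{k-1}(h_j)^2$. Since
\[
\inf_c\big(|1+\ell_k(c)|^2+\cN_k(c)^2\big)=(1+\|\ell_k\|^2)^{-1}\le4/5,
\]
we also have $d_k(h_k)^2\le\frac45(1+\varepsilon_k)d_{k-1}(h_k)^2$. Each $h_j$ recurs infinitely often, so $d_k(h_j)\to0$. For $j\le k$ the squared distance from $h_j$ to $\mathcal W_k$ in $L^2(\Sigma)$ is at most $d_k(h_j)^2\prod_{l>k}(1+\varepsilon_l)$. The $h_j$ span a dense subspace of $L^2(\Sigma)$, and hence so do the chosen exponentials. \qed

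\section{Outlook}

We have settled the existence of Schauder bases of translates in $L^2$, and in $L^p$ for every finite $p>(1+\sqrt5)/2$. We do not settle the range $1<p\le(1+\sqrt5)/2$. The restriction enters only through the first inequality in \eqref{gamma}. Our construction uses $K$ convolution factors of width about $K^p$, and the $p$-th power of the resulting change of the generator is about $K^{1+p-p^2}$. We do not know whether this reflects a true obstruction.

We have made no attempt to control the growth of the $\lambda_n$, and it would be interesting to know which sets of translations can occur. Finally, the proof of Theorem~E adds distant pieces to the spectrum. It leaves open whether a bounded spectrum can carry a Schauder basis of exponentials of density zero.

\appendix

\section{Translates of a test function}

\begin{proof}[Proof of Lemma~\ref{cyclic}]
Suppose that $\phi\in L^{p'}(\R)$ is orthogonal to all translates of $g$. Then the distribution $\hat\phi$ is supported in the real zero set of the entire function $\hat g$, which is discrete. If $\hat\chi\in C_c^\infty(\R)$, then $\chi*\phi$ has finite spectrum and is thus an exponential polynomial. It belongs to $L^{p'}$ with $p'<\infty$, so it vanishes. Hence $\phi=0$, and the Hahn--Banach theorem applies.
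\end{proof}

\section{Bases of complemented subspaces}

\begin{proof}[Proof of Lemma~\ref{pel}]
This is Pe{\l}czy\'nski's decomposition method~\cite{AK}. Put $Y=\ker Q$, $Z=\ran Q$ and $L^p=L^p[0,1]$. The spaces $L^p(G)$, $L^p(\Delta)$, $L^p\oplus_pL^p$ and $\ell^p(L^p)$ are all isometric to $L^p$. By assumption $Y=Y'\oplus_pL^p(\Delta)$ for a subspace $Y'$, so $Y\cong Y\oplus_pL^p$. On the other hand,
\[
L^p\cong\ell^p(Y)\oplus_p\ell^p(Z)\cong Y\oplus_p\ell^p(Y)\oplus_p\ell^p(Z)\cong Y\oplus_pL^p .
\]
These isomorphisms and their inverses are bounded in terms of $\|Q\|$. Thus $Y\cong L^p$, and the image of the Haar basis is the required basis.
\end{proof}

\end{document}
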